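\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{convention}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\tX}{\widetilde X}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\alg}{\pi_1^{\rm alg}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bN}{\mathbf N}
\newcommand{\bS}{\mathbf S}

\begin{document}
\title[Finiteness of algebraic fundamental groups]{Finiteness of algebraic fundamental groups of surfaces without symmetric differentials}
\author{Claude}
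\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex projective surface with no nonzero symmetric differential has finite algebraic fundamental group. This answers Esnault's question for the algebraic fundamental group in dimension two. We show that if this group is infinite and the topological fundamental group has no linear representation with infinite image, then the cotangent bundle is big.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mathbb C$. We study which negativity conditions on differential forms force a fundamental group to be finite.

The usual condition is on the canonical class. Xu \cite{Xu14} proved that the algebraic fundamental groups of klt singularities and of smooth loci of log Fano pairs are finite. Tian and Xu \cite{TX17} treated the topological groups for klt threefold singularities and for canonical Fano threefolds, and Braun \cite{Bra21} settled both finiteness conjectures in every dimension. For klt Calabi--Yau spaces, virtual abelianity is proved in \cite{FGSW26}. None of this applies to varieties of general type. The following question, recorded in \cite{BKT13}, proposes a criterion that does. A \emph{symmetric differential} on $X$ is a section of $S^m\Omega_X$ with $m>0$.

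\begin{ques}[Esnault]\label{q-esnault}
Let $X$ be a smooth projective variety with no nonzero symmetric differential. Is its fundamental group finite?
\end{ques}

Building on work of Arapura, Katzarkov, Zuo and Klingler, the linear case was solved by Brunebarbe, Klingler and Totaro \cite[Theorem 0.1]{BKT13}: if $\pi_1(X)$ has a finite dimensional representation with infinite image over some field, then $X$ has a nonzero symmetric differential. They point out that this need not cover infinite residually finite groups. Surfaces of general type without symmetric differentials are plentiful (see \cite{BOR26}), and the question has been open already for them.

We answer it for surfaces and for the algebraic fundamental group $\alg(X)$, the profinite completion of $\pi_1(X)$.

\begin{thm}\label{thm-main}
Let $X$ be a smooth projective surface with $H^0(X,S^m\Omega_X)=0$ for all $m>0$. Then $\alg(X)$ is finite. In particular, if $\pi_1(X)$ is residually finite, then it is finite.
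\end{thm}

There is a local consequence, with no condition on discrepancies.

\begin{cor}\label{cor-local}
Suppose that a normal threefold singularity has a projective resolution whose exceptional set is a smooth surface, contracted to the point, with no nonzero symmetric differential. Then the fundamental group of its link has finite profinite completion.
\end{cor}

Theorem \ref{thm-main} follows from \cite{BKT13} and the next result, which gives the largest possible supply of symmetric differentials when no linear representation is available.

\begin{thm}\label{thm-big}
Let $X$ be a smooth projective surface such that $\alg(X)$ is infinite and every finite dimensional complex representation of $\pi_1(X)$ has finite image. Then $X$ is of general type and $\Omega_X$ is big.
\end{thm}

Here is the idea of the proof. Suppose $\Omega_X$ is not big. For a finite \'etale $G$-cover $Y\to X$, the cover $(Y\times Y)/G$ of $X\times X$ contains a copy of the diagonal, with conormal bundle $\Omega_X$. Sections vanishing to high order along it are forced to be small on a region, which determines a subset $K\subset G$. An intersection inequality shows that a positive proportion of the quotients $h^{-1}g$, for $g,h\in K$, lie in $K$ again. Thus $K$ contains a large part of a coset of an approximate group.

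The second step shows that these approximate groups can be chosen almost invariant under conjugation. Otherwise a fibrewise Monge--Amp\`ere energy would give nonconstant positive pluriharmonic functions on the universal cover, and these would make $\Omega_X$ big. Finally, we use property (T) and the Breuillard--Green--Tao theorem to exclude such approximate groups in a just-infinite quotient of $\alg(X)$.

We do not settle Question \ref{q-esnault} in full. Dimension two is needed in Sections \ref{s-notbig} and \ref{ss-triangles}, and finite quotients are essential in Section \ref{s-finite}. There are surfaces with infinite $\pi_1$ and trivial $\alg$ \cite{HW26}, about which our theorems say nothing.

\begin{rem}
Several ingredients have a history. Comparing sections on a cover with their jets along a compact subvariety goes back to Nori and to Napier--Ramachandran \cite{NR98}. The compact diagonal in a cover of $X\times X$ is used, for a spectral problem, in \cite{OAI26}. The regions that we use were studied in \cite{Ber09, RWN17}. The Riemann--Roch argument in Lemma \ref{l-int} is that of Bogomolov \cite{Bog77} and Sakai \cite{Sak79}, and Section \ref{ss-pluri} follows the curvature method of \cite{BKT13}. Ultraproducts of approximate groups come from \cite{Hru12}. In Section \ref{ss-end} we adapt an argument on separable commensurated subgroups from \cite{CKRW20}, and an argument on vertex-transitive graphs from \cite{PSV12}.
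\end{rem}

\begin{convention}
We write $\pi=\pi_1(X)$, and $\tX$ for the universal cover. Let $p\colon\PP\to X$ be the bundle of tangent lines and $\zeta$ its tautological class, so that $\Omega_X$ is big if and only if $\zeta$ is big. Pull-backs of divisor classes and forms are usually omitted. We normalize $dd^c$ and Lelong numbers so that $\log|z|^2$ has Lelong number one. For positivity and pluripotential theory we refer to \cite{Laz04, GZ17}.
\end{convention}

\section{Preliminary}

\subsection{Envelopes}\label{ss-env}
Let $M$ be a projective manifold of dimension $n$, let $\mathcal L$ be an ample line bundle with K\"ahler curvature form $\theta$, and let $\Delta\subset M$ be a connected submanifold. Denote by $E$ the exceptional divisor of the blow-up of $\Delta$. For $t>0$, a \emph{competitor} is a $\theta$-psh function $u\le0$ with Lelong number at least $t$ along $\Delta$. The \emph{envelope} $\varphi_t$ is the supremum of all competitors. It is either a competitor or identically $-\infty$. We call the open set $\{\varphi_t<0\}$ the \emph{domain of multiplicity $t$}.

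Every component of the domain meets $\Delta$, since otherwise we could replace $\varphi_t$ by $0$ on it. So the domain is connected. We use the following results.

\begin{enumerate}
\item The Monge--Amp\`ere measure of the equilibrium metric of a big line bundle is the curvature volume form restricted to the contact set \cite{Ber09}. Applied to $\mathcal L-tE$, and extended to all $t$ by monotonicity, this gives
\[
V(t):=\int_{\{\varphi_t<0\}}\theta^n=\vol(\mathcal L)-\vol(\mathcal L-tE).
\]
\item Let $\tau$ be the pseudoeffective threshold of $E$. For $0<t<\tau$, the divisor $E$ is not contained in the augmented base locus of $\mathcal L-tE$. If $w(t)$ is the restricted volume of $\mathcal L-tE$ on $E$, then $V(t)=n\int_0^tw(s)\,ds$, and $w^{1/(n-1)}$ is concave on $(0,\tau)$ \cite{LM09, ELMNP09}.
\item For rational $t\in(0,\tau)$ and $m$ large and divisible, the restriction of $|m(\mathcal L-tE)|$ to $E$ is birational. If $mD_m$ is its moving part on a resolution, then $D_m^{n-1}\to w(t)$ \cite[Theorem 2.13]{ELMNP09}.
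\end{enumerate}
For $n=4$, concavity gives
\begin{equation}\label{e-doubling}
V(\lambda t)\le\lambda^4V(t)\quad(\lambda\ge1),\qquad V(t)\le32\,t\,w(t)\quad(2t\le\tau).
\end{equation}

\subsection{Approximate groups}\label{ss-approx}
A \emph{$k$-approximate group} is a finite symmetric subset $A\ni1$ of a group such that $A^2$ is covered by $k$ left translates of $A$. If $\Lambda$ is a subgroup and $j\ge2$, then $A^j\cap\Lambda$ is an approximate group with constant depending only on $k$ and $j$. If $l$ cosets of $\Lambda$ cover $A$, then $l$ translates of $A^j\cap\Lambda$ cover $A$.

The first theorem below is the noncommutative Balog--Szemer\'edi--Gowers theorem.

\begin{thm}[{\cite[Theorem 5.4]{Tao08}}]\label{t-bsg}
For every $\delta>0$ there is $k$ with the following property. Let $B\subset K$ be finite subsets of a group such that at least $\delta|K|^2$ pairs $(h,g)\in K\times B$ satisfy $h^{-1}g\in K$. Then there are a $k$-approximate group $A$ and an element $g_0$ with $|A|\le k|K|$ and $|B\cap Ag_0|\ge|K|/k$.
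\end{thm}

\begin{thm}[{\cite[Theorem 1.6]{BGT12}}]\label{t-bgt}
For every $k$ there is $l$ with the following property. If $A$ is a $k$-approximate group, there are subgroups $H\lhd\Lambda\subset\langle A\rangle$ such that $H\subset A^4$, the group $\Lambda/H$ is nilpotent of class at most $l$, and $l$ left cosets of $\Lambda$ cover $A$.
\end{thm}

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits, and the words ``almost all'' and ``bounded'', refer to it when applied to sequences. Let $\mathbf\Gamma$ be the ultrapower of a group $\Gamma$. A sequence of subsets $B_i\subset\Gamma$ defines an \emph{internal} subset $\bB\subset\mathbf\Gamma$. Given numbers $v_i\to\infty$, the formula $\mu(\bB)=\lim|B_i|/v_i$ extends to the \emph{Loeb measure}, which is countably additive and invariant under left and right translations. We use it only on countable unions of internal sets of finite measure. There, a measurable set of finite measure differs from an internal set by a null set.

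An \emph{ultra approximate group} will mean an internal set $\bA$ given by $k$-approximate groups for a fixed $k$, with $0<\mu(\bA)<\infty$. Two of them are \emph{commensurable} if each is covered by finitely many translates of the other. If $\mu(\bA g\cap\bA'g')>0$, then $\mu(\bA^2\cap\bA'^2)>0$, and $\bA,\bA'$ are commensurable by Ruzsa's covering lemma.

\section{Surfaces whose cotangent bundle is not big}\label{s-notbig}

In this section and the next, $X$ is a smooth projective surface of general type and $\Omega_X$ is not big. Fix a very ample line bundle $L$ with K\"ahler curvature form $\omega$. Since $\zeta+kL$ is ample for large $k$,
\begin{equation}\label{e-notbig}
\zeta-\delta L\text{ is not pseudoeffective for any }\delta>0.
\end{equation}

\subsection{An intersection inequality}

\begin{lem}\label{l-int}
There are $\epsilon,N_0,c>0$ with the following property. Let $\sigma\colon X'\to X$ be a birational morphism from a smooth projective surface, let $\beta$ be a nef class on $X'$, and let $\PP'\to\PP\times_XX'$ be a projective birational morphism.
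\begin{enumerate}
\item If $L\cdot\beta=1$, then $\zeta+N_0\beta-\epsilon L$ is pseudoeffective.
\item If $D$ is a nef class on $\PP'$ and $s\zeta+2L-D$ is pseudoeffective for some $s\ge0$, then $D^2\cdot\beta\ge c\,D^3\,(L\cdot\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\beta$ is rational. Choose a rational $\epsilon>0$ such that $K_X-3\epsilon L$ is big, and put $B=N_0\beta-\epsilon L$. Since $K_X\cdot\beta\ge3\epsilon$,
\[
(\zeta+B)^3=c_1^2(X)-c_2(X)+3K_X\cdot B+3B^2\ge3\epsilon N_0-C,
\]
where $C$ depends only on $X,L,\epsilon$. Choose an integer $N_0$ that makes this positive. By Riemann--Roch, $H^0$ or $H^2$ of $S^m\sigma^*\Omega_X\otimes\mathcal O(mB)$ is nonzero for infinitely many $m$. In the first case we are done. In the second, Serre duality and $T_X=\Omega_X(-K_X)$ show that $\zeta-K_X-B$ is pseudoeffective. Then so is $\zeta-2\epsilon L$, contrary to \eqref{e-notbig}.

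(2) We may assume $L\cdot\beta=1$. Let $\lambda>0$ satisfy $3\lambda D^2\cdot\beta<D^3$. By Siu's inequality \cite[Theorem 2.2.15]{Laz04}, $D-\lambda\beta$ is big. Hence $s\zeta+2L-\lambda\beta$ is big. Adding $\lambda/N_0$ times the class in (1), we see that
\[
(s+\lambda/N_0)\zeta+(2-\epsilon\lambda/N_0)L
\]
is pseudoeffective. By \eqref{e-notbig}, $\lambda\le2N_0/\epsilon$. So $c=\epsilon/(6N_0)$ works.
\end{proof}

\subsection{Pluriharmonic maps}\label{ss-pluri}
Let $q$ be a smooth semipositive Hermitian form on $T_X$ such that $\log q$ is psh on the total space. Then neither of the following can occur.
\begin{enumerate}
\item[(a)] The curvature induced by $q$ on $\zeta$ is smooth and strictly positive on a nonempty open subset of $\PP$.
\item[(b)] The form $q$ is induced by a singular metric on the dual of an invertible subsheaf $\mathcal N\subset\Omega_X$, and its curvature is smooth and nonzero on a nonempty open set.
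\end{enumerate}
In case (a), $\zeta$ would be big by \cite[Theorem 1.2]{Bou02}. In case (b), $c_1(\mathcal N)$ contains a positive current that is not supported on curves, so the positive part $\beta$ of its Zariski decomposition is nonzero. Then $\zeta-\beta$ is pseudoeffective, and Lemma \ref{l-int}(1) contradicts \eqref{e-notbig}.

\begin{prop}\label{p-L1}
Let $\pi$ act by lattice isometries on a space $L^1(\Xi)$. Then every equivariant pluriharmonic map $h$ from $\tX$ to the positive cone of $L^1(\Xi)$ is constant.
\end{prop}

\begin{proof}
Using local power series, we regard $h$ as a family of nonnegative pluriharmonic functions $h_\xi$, and discard those that vanish identically. By Harnack's inequality,
\[
q(v)=\int_\Xi\frac{|\partial h_\xi(v)|^2}{h_\xi}\,d\xi
\]
is a smooth Hermitian form. It is invariant, because the integrand is homogeneous of degree one in $h$. The forms $\partial h_\xi$ are holomorphic and $-i\partial\bar\partial\log h_\xi=i\,\partial h_\xi\wedge\bar\partial h_\xi/h_\xi^2$. Therefore $\log q$ is psh, and where $q(v)\neq0$ we have
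\begin{equation}\label{e-fisher}
i\partial\bar\partial\log q(v)\ge\frac1{q(v)}\int_\Xi\frac{|\partial h_\xi(v)|^2}{h_\xi^3}\,i\,\partial h_\xi\wedge\bar\partial h_\xi\,d\xi .
\end{equation}

Suppose $q$ is nondegenerate at a point. For all but countably many directions $v$ there, $\partial h_\xi(v)\ne0$ for almost every $\xi$ with $\partial h_\xi\neq0$. For such $v$, the right side of \eqref{e-fisher} is a positive definite form on the base. The curvature of $\zeta$ is also positive on the fibre, so we are in case (a). If $q$ has generic rank one, then \eqref{e-fisher} puts us in case (b). Hence $q=0$.
\end{proof}

\begin{prop}\label{p-T}
If every finite dimensional complex representation of $\pi$ has finite image, then $\pi$ has Kazhdan's property {\rm(T)}.
\end{prop}

\begin{proof}
Otherwise, by \cite{Mok95, KS97}, there is a nonconstant harmonic map from $\tX$ to a real Hilbert space, equivariant for an affine isometric action. By the K\"ahler identities it is pluriharmonic. Integrating the $(1,0)$-part of its differential gives a nonconstant holomorphic map $f$ from $\tX$ to a complex Hilbert space $\mathcal H$, again equivariant for an affine isometric action. It suffices to show that the affine span of $f(\tX)$ is finite dimensional. Indeed, $\pi$ then acts on the span through a finite group, so $f$ descends to a compact cover and is constant.

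Put $q(v)=|df(v)|^2$. If $f$ has rank one, then $df$ has constant direction, since (b) does not occur. So the image lies in a line.

Suppose $f$ has rank two, and let $\mathrm{II}$ be its second fundamental form at a general point. The curvature of $\zeta$ is strictly positive at $v$ if and only if $\mathrm{II}(v,\cdot)$ is injective. Two independent binary quadratic forms have nonzero Jacobian. As (a) does not occur, $\mathrm{II}$ is therefore the product of one normal vector and one quadratic form $(b_{ij})$. If $b=0$, the image lies in a plane. If $b$ has rank two, then modulo the osculating $3$-space the third derivatives of $f$ have the form $b_{ij}c_k$. Symmetry in $i,j,k$ forces $c_k=0$, so the osculating space is constant.

It remains to exclude rank one. In that case the Gauss map of $f$ has rank one. Resolve it by a birational morphism $X'\to X$. The tangent planes form a bundle $\mathcal V$ on $X'$, and $\mathcal V^*$ is a nef subsheaf of the pull-back of $\Omega_X$. Its first Chern class $\beta$ satisfies $\beta\ne0$ and $\beta^2=0$. Let $\zeta'$ be its tautological class, and put $D=s\zeta'+L$ on a common resolution. Then
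\[
D^3\ge3s^2L\cdot\beta,\qquad D^2\cdot\beta=2sL\cdot\beta .
\]
For large $s$ this contradicts Lemma \ref{l-int}(2).
\end{proof}

\section{Neighborhoods of the diagonal}\label{s-diag}

Let $G$ be a finite quotient of $\pi$ and $Y\to X$ the corresponding cover. Put $Z=Y^2/G$. This is an \'etale cover of $X^2$, and the diagonal of $Y$ gives a submanifold $\Delta\cong X$. The exceptional divisor of its blow-up is $\PP$, with conormal class $\zeta$. We often pull objects on $Z$ back to $\tX\times Y$.

Write $L(a,b)$ for the pull-back of $L^a\boxtimes L^b$, with curvature $a\omega_1+b\omega_2$, and $U_t(a,b)$ for its domain of multiplicity $t$. Put $U_t=U_t(1,1)$, with envelope $\varphi_t$. The domain $U_t(a,b)$ increases with $t$ and decreases with $a$ and $b$, and $U_t(a,a)=U_{t/a}$.

We measure sets with the probability measure on $X$ proportional to $\omega^2$, and with its products and pull-backs. Thus $Z$ has measure $|G|$. Let $v(t)$ be the measure of $U_t$. It is a fixed multiple of $V(t)$, so \eqref{e-doubling} applies. Since $w(s)\le\vol(s\zeta+2L)$, the number $v(t)$ is bounded in terms of $t$, independently of $G$.

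\emph{Positive constants $c,C,\dots$ do not depend on $G$, $t$ or $a$.} Local estimates are uniform because all the spaces involved cover fixed compact manifolds.

\subsection{Sheets}
Fix a relatively compact Borel fundamental domain $F\subset\tX$. The \emph{sheet} of $g\in G$ is the image of $F\times gF$ in $Z$. Let $K_t\subset G$ be the set of elements whose sheet meets $U_t$.

\begin{lem}\label{l-sheets}
Let $t\ge1$.
\begin{enumerate}
\item For every $R$ there is $C_R$ such that $U_{C_Rt}$ contains the $R$-neighborhood of $U_t$.
\item We have $v(t)\le|K_t|\le Cv(t)$. For $\gamma,\gamma'\in\pi$ we have $\gamma K_t\gamma'\subset K_{\lambda t}$, where $\lambda$ depends only on $\gamma,\gamma'$.
\item The elements of $K_t$ have word length at most a number $\ell(t)$ independent of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $\varphi_{t'}$ vanishes at some point within distance $R$ of $o\in Z$. By compactness and the uniform Skoda theorem, there is $\alpha=\alpha(R)\in(0,1]$ such that the integral of $e^{-\alpha\varphi_{t'}}$ over the unit ball at $o$ is bounded in terms of $R$. H\"ormander's estimate then gives, for a fixed $m_0$, a section $s$ of $L(m_0,m_0)$ with $|s(o)|=1$ and $\int|s|^2e^{-\alpha\varphi_{t'}}$ bounded in terms of $R$.

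The section $s$ vanishes to order at least $\alpha t'-2$ along $\Delta$. Since $\varphi_{t'}\le0$, it also satisfies $|s|^2\le C_1$, with $C_1=C_1(R)$. The function $u=\log(|s|^2/C_1)\le0$ is then bounded in $C^2$ on a ball of definite radius about $o$. Let $\chi$ be a cut-off function on this ball with $\chi(o)=1$. For a small $\epsilon=\epsilon(R)$, the function $\epsilon(1-\chi)u$ is $(\omega_1+\omega_2)$-psh and vanishes at $o$. It is a competitor for $U_t$ if $\epsilon(\alpha t'-2)\ge t$, and in that case $o\notin U_t$.

(2) This follows from (1) and \eqref{e-doubling}.

(3) The closures of the sheets of $g$ and $g'$ meet only if $g'=\gamma g\gamma'$ with $\gamma,\gamma'$ in a fixed finite subset of $\pi$. Now $U_t$ is connected, $1\in K_t$, and $|K_t|$ is bounded in terms of $t$.
\end{proof}

\subsection{Counting triangles}\label{ss-triangles}
Put $Z'=Y^3/G$. A point $(x,y,z)\in Z'$ is an \emph{$(a,t)$-triangle} if
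\[
(x,y)\in U_{3t/2a},\qquad(x,z)\in U_{3t}(2a,1),\qquad(y,z)\in U_{3t}(2a,1).
\]
If $(x,y)$ lies in the sheet of $h$ and $(x,z)$ in the sheet of $g$, then $(y,z)$ lies in the sheet of $h^{-1}g$. For a triangle with $a\ge1$, all three elements belong to $K_{3t}$.

\begin{prop}\label{p-triangles}
Let $t\ge a\ge1$ be integers with $16v(t)<|G|$. Then the $(a,t)$-triangles have measure at least $c\,v(t)\,v(t/a)/a$.
\end{prop}

\begin{proof}
Consider on $Z'$ the line bundle $\mathcal L=L(2a,2a,1)$ and the small diagonal $\Delta'$. Competitors on $Z$ pull back to competitors under the three projections. So the domain of multiplicity $3t$ consists of triangles. The curvature volume form of $\mathcal L$ is a constant times $a^4$ times our measure. By Section \ref{ss-env}(1), it suffices to prove
\begin{equation}\label{e-goal}
\vol(\mathcal L)-\vol(\mathcal L-3tE')\ge c\,a^3v(t)v(t/a),
\end{equation}
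where $E'$ is the exceptional divisor over $\Delta'$.

By \eqref{e-doubling} we have $v(2t)<|G|$, so $2t<\tau$. Fix $m$ large and divisible. Let $W$, respectively $W'$, be the space of leading terms of the sections of $L(m,m)$, respectively $L(am,am)$, that vanish to order $tm$ along $\Delta$. These are birational linear systems on $\PP$. Let $mD$ and $mD'$ be their moving parts. By Section \ref{ss-env}(3) we may assume
\[
D^3\ge w(t)/2,\qquad(D'/a)^3\ge w(t/a)/2 .
\]
By flattening, choose a smooth birational model $X'\to X$ over which the strict transforms of both graphs are flat. Then $\eta=p_*D^2$ and $\eta'=p_*D'^2$ are nef classes on $X'$. The fibre product of the two graphs over $X'$ is birational to $\PP\times_X\PP$, and on it $D^2\cdot D'^2=\eta\cdot\eta'$. Apply Lemma \ref{l-int}(2) to $(D,\eta')$ and to $(D'/a,L)$. With \eqref{e-doubling}, this gives
\begin{equation}\label{e-eta}
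\eta\cdot\eta'\ge c\,a^2w(t)w(t/a)\ge c'a^3v(t)v(t/a)/t^2 .
\end{equation}

The projections $(x,z)$ and $(x,y)$ identify the conormal bundle of $\Delta'$ with $\Omega_X\oplus\Omega_X$. Pull back the sections defining $W$ by the first, and those defining $W'$ by the second. Products of $i$ sections of the first kind and $j$ of the second have leading terms of bidegree $(itm,jtm)$. For large $i,j\le n$, the dimension of the span of these terms is the Hilbert polynomial of the birational image of $\PP\times_X\PP$. It is therefore at least
\[
\tfrac14m^4i^2j^2\,\eta\cdot\eta'-O(n^3).
\]
Fix a section $s$ of a power of $L(1,1)$ that vanishes to order exactly one along $\Delta$. Multiply the above products by $s(x,z)^ks(x,y)^l$, where $0\le k,l<tm$. Multiply further by sections not vanishing identically on $\Delta'$, so that all products become sections of one power $\mathcal L^{nm+O(1)}$. Distinct $(i,j,k,l)$ give distinct bidegrees, and all orders of vanishing are less than $3tnm$ for large $n$. Summing over $i,j\le n$, we get
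\[
\tfrac1{36}t^2(nm)^6\,\eta\cdot\eta'-O(n^5)
\]
independent jets. So the left side of \eqref{e-goal} is at least $20t^2\eta\cdot\eta'$, and \eqref{e-eta} finishes the proof.
\end{proof}

\subsection{Mass along the fibres}
The next lemma compares the fibres of $U_t(a,1)$ with the Monge--Amp\`ere mass, at depth about $a$, of a function that does not depend on $a$.

\begin{lem}\label{l-mass}
There is an integer $\lambda_0$ with the following property. Let $1\le a\le\min(t,N)$ and $u=\max(\varphi_{\lambda_0t},-N)$, and assume $\varphi_{\lambda_0t}\not\equiv-\infty$. For $x\in F$ put $u_x=u(x,\cdot)$. Then on $Y$,
\[
\one_{\{z:(x,z)\in U_t(a,1)\}}\,\omega^2\le9\cdot\one_{\{u_x\le-a/3\}}(\omega+dd^cu_x)^2+dd^c\Theta_x .
\]
Here $\Theta_x$ is a current depending measurably on $x$ and supported in the closure of $\{u_x<0\}$, whose mass on unit balls is bounded in terms of $N$.
\end{lem}

\begin{proof}
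By Demailly's regularization \cite{Dem92}, there is a $2(\omega_1+\omega_2)$-psh function $\varphi$ on $Z$ with analytic singularities, such that $\varphi_{\lambda_0t}\le\varphi\le1$ and the Lelong number of $\varphi$ along $\Delta$ is at least $\lambda_0t-1$. The function
\[
\bar\varphi(z)=\max_{x\in\overline F}\varphi(x,z)
\]
is continuous from $Y$ to $[-\infty,1]$. Let $\psi$ be the largest $\omega$-psh function on $Y$ that is at most $0$ everywhere and at most $-a$ on $\{\bar\varphi<-a\}$. Then $\max(u_x,-a)\le\psi\le0$ for $x\in F$.

\medskip
\emph{Step 1. If $x_0\in F$ and $\psi(z_0)=0$, then $(x_0,z_0)\notin U_t(a,1)$.}

Fix $m_0$ large and $\alpha>0$ small. Let $e^{b(x,z)}$ be the supremum of $|s(x)|^2$ over all $s\in H^0(Y,L^{m_0})$ with $\int_Y|s|^2e^{-\alpha\varphi(\cdot,z)/a}\le1$. By the plurisubharmonic variation of Bergman kernels \cite[Theorem 0.1]{BP08}, after upper semicontinuous regularization $b$ is a function on $Z$ with
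\[
dd^cb\ge-m_0\omega_1-(2\alpha/a)\omega_2 .
\]
The mean value inequality gives $b\le C$. Applied on balls of radius $d(x,z)$, it also shows that the Lelong number of $b$ along $\Delta$ is at least $\alpha(\lambda_0t-1)/a-2$. If $\bar\varphi(z)\ge-2a$, then the $2\omega$-psh function $\varphi(\cdot,z)/a\le1$ is at least $-2$ somewhere on $\overline F$. The Skoda and H\"ormander estimates, used as in Lemma \ref{l-sheets}, then give $b(\cdot,z)\ge-C$ on a fixed neighborhood of $\overline F$.

Let $B=\{|x-x_0|<1\}$ be a coordinate ball of definite size in this neighborhood that embeds in $X$, so that $B\times Y$ is open in $Z$. The function $\phi=a(b-C)$ is nonpositive on $Z$, and $\phi\ge-C_1a$ on the open set $O=B\times\{\bar\varphi>-2a\}$. On $O$, replace $\phi$ by
\[
\max\bigl(\phi,\ 2C_1(\psi(z)-a|x-x_0|^2)\bigr).
\]
This changes $\phi$ only on the compact subset $\{|x-x_0|^2\le\frac12,\ \bar\varphi\ge-a\}$ of $O$. For large $\lambda_0$, this subset misses $\Delta$, where $\phi=-\infty$. The new function is nonpositive, vanishes at $(x_0,z_0)$, and is $C_2(a\omega_1+\omega_2)$-psh, with $C_2$ independent of $\lambda_0$. Its Lelong number along $\Delta$ is at least $\alpha(\lambda_0t-1)-2a$. Since $a\le t$, we can fix $\lambda_0$ so that this is at least $C_2t$. Dividing by $C_2$ gives a competitor that vanishes at $(x_0,z_0)$.

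\medskip
\emph{Step 2.} Put $T=\omega+dd^cu_x$ and $T_\psi=\omega+dd^c\psi$. The measure $T_\psi^2$ vanishes on $\{\psi<0,\ \bar\varphi>-a\}$ by balayage, and it is at most $\omega^2$ on the contact set $\{\psi=0\}$. Since $\{\bar\varphi\le-a\}\subset\{u_x\le-a\}$, we get
\[
\one_{\{\psi<0\}}\omega^2\le(\omega^2-T_\psi^2)+\one_{\{u_x\le-a\}}T_\psi^2 .
\]
Let $\psi'=\max(\psi,3u_x+a)$. The first entry is strictly larger on $\{u_x\le-a\}$, and the second on $\{u_x>-a/3\}$. By plurifine locality,
\[
\one_{\{u_x\le-a\}}T_\psi^2\le\bigl((3\omega+dd^c\psi')^2-9T^2\bigr)+9\cdot\one_{\{u_x\le-a/3\}}T^2 .
\]
Together with Step 1, this proves the lemma with
\[
\Theta_x=-\psi(\omega+T_\psi)+(\psi'-3u_x-a)(3\omega+dd^c\psi'+3T).
\]
The bound on its mass is the Chern--Levine--Nirenberg inequality.
\end{proof}

\section{Finiteness of \texorpdfstring{$\alg(X)$}{the algebraic fundamental group}}\label{s-finite}

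Most of this section is the proof of the following statement.

\begin{prop}\label{p-main}
Let $X$ be a smooth projective surface of general type. Assume that $\Omega_X$ is not big and that every finite dimensional complex representation of $\pi$ has finite image. Then $\alg(X)$ is finite.
\end{prop}

Suppose that $\alg(X)$ is infinite. By Proposition \ref{p-T}, $\pi$ has property (T). In particular its subgroups of finite index, and the open subgroups of the quotients of $\alg(X)$, have finite abelianization. So each of them has only finitely many nilpotent quotients of a given class, all finite. Recall also that a finitely generated group has finitely many subgroups of each index.

\subsection{A just-infinite quotient}

\begin{lem}\label{l-ji}
The group $\alg(X)$ has an infinite quotient $P$ in which every nontrivial closed normal subgroup is open. No nontrivial element of $P$ has an open centralizer.
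\end{lem}

\begin{proof}
We claim that for every $d$ there is $d'$ such that every sufficiently large finite quotient $G$ of $\pi$ has a quotient of order between $d$ and $d'$.

Let $0<\delta<1/16$. If $G$ is large, then by \eqref{e-doubling} there is an integer $t\ge1$ with $\delta|G|/16\le v(t)\le\delta|G|$. Apply Proposition \ref{p-triangles} with $a=1$, and then Theorem \ref{t-bsg} to $B=K=K_{3t}$. We get a $C$-approximate group $A$ with $c\delta|G|\le|A|\le C\delta|G|$, where $c$ and $C$ do not depend on $\delta$. Let $H\lhd\Lambda$ be as in Theorem \ref{t-bgt}. The index of $\Lambda$ is bounded in terms of $\delta$, hence so is the order of the nilpotent group $\Lambda/H$. On the other hand, $|H|\le|A^4|\le C'\delta|G|$. For small $\delta$, the quotient of $G$ by the normal core of $H$ proves the claim.

Consider a chain of closed normal subgroups of infinite index in $\alg(X)$. For each $d$, every member lies in one of the finitely many open normal subgroups of index between $d$ and $d'$. So one of these contains the whole chain, and the closure of the union has infinite index. Zorn's lemma gives $P$.

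If $h\ne1$ had an open centralizer, then its closed normal closure would be open and centralized by an open subgroup. Then $P$ would have an open abelian subgroup, which is impossible.
\end{proof}

Let $\Gamma$ be the image of $\pi$ in $P$. It is dense and has property (T). Take $\ell$ in Lemma \ref{l-sheets} to be increasing. For each $i\in\mathbb N$, choose a finite quotient $G_i$ of $P$ so large that the ball of radius $4\ell(i^2)+i$ in $\Gamma$ injects into it, and $16v(i^2)<|G_i|$. We apply Section \ref{s-diag} with $G=G_i$ and $t=i$, and write $Y_i$ for the cover and $v_i=v(i)$. By Lemma \ref{l-sheets}, $v_i\to\infty$.

For $\lambda\le i$ we lift $K_{\lambda i}$ to the ball of radius $\ell(i^2)$ in $\Gamma$. This respects relations of the form $h^{-1}g=g'$. For $\lambda\in\mathbb N$, let $\bK_\lambda\subset\mathbf\Gamma$ be the resulting internal set, and let $\mu$ be the Loeb measure normalized by $v_i$. By Lemma \ref{l-sheets} and \eqref{e-doubling}, $\mu(\bK_\lambda)$ is finite, and $\bK=\bigcup_\lambda\bK_\lambda$ is invariant under left and right multiplication by $\Gamma$.

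\subsection{Construction of an invariant measure}
A \emph{block} is a set $\bA g$, where $\bA$ is an ultra approximate group and $g\in\mathbf\Gamma$. Since $\mu$ is $\sigma$-finite on $\bK$, there is a countable family of blocks whose union contains, up to a null set, the intersection of $\bK$ with any given block. As $\gamma\bA g\gamma'=(\gamma\bA\gamma^{-1})\gamma g\gamma'$, we may take the family to be stable under $\Gamma\times\Gamma$. Let $\bS$ be the intersection of its union with $\bK$.

Fix an integer $a\ge1$. For $g\in G_i$, let $d_{a,i}(g)\in[0,1]$ be the measure of the part of $U_{3i}(2a,1)$ in the sheet of $g$. Let $d_a$ be the limit function on $\bK$.

\begin{lem}\label{l-share}
We have $\int_{\bS}d_a\,d\mu\ge c/a$, with $c$ independent of $a$.
\end{lem}

\begin{proof}
Choose $B_i\subset K_{3i}$ such that $\bB$ equals $\bK_3\setminus\bS$ up to a null set. Every block meets $\bB$ in a null set. By Theorem \ref{t-bsg}, the $(a,i)$-triangles whose side $(x,z)$ lies in a sheet of $B_i$ have measure $o(v_i^2)$. The other triangles have measure at most
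\[
|K_{3i/2a}|\sum_{g\in K_{3i}\setminus B_i}d_{a,i}(g)\le C\,v(i/a)\sum_{g\in K_{3i}\setminus B_i}d_{a,i}(g).
\]
Compare this with Proposition \ref{p-triangles}, and divide by $v_i\,v(i/a)$, which is at least $v_i^2/a^4$.
\end{proof}

Let $\mathcal R$ be the $\sigma$-algebra of measurable subsets of $\bS$ that are invariant under \emph{right} multiplication by $\Gamma$. The group $\Gamma$ acts on $\mathcal R$ by left multiplication.

\begin{prop}\label{p-measure}
There is a left $\Gamma$-invariant probability measure $\nu$ on $\mathcal R$ that vanishes on $\mu$-null sets.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the space of finite signed measures on $\mathcal R$ that vanish on $\mu$-null sets. It is the $L^1$-space of the restriction to $\mathcal R$ of a probability measure equivalent to $\mu$, and $\Gamma$ acts on it by lattice isometries.

\medskip
\emph{Step 1. Averaging.} Let $R_i$ be currents on $\tX\times Y_i$ with uniformly bounded mass on unit balls, supported over the closure of $U_{\lambda i}$ for a fixed $\lambda$. For $g=(g_i)\in\bK$, let $R_g$ be the weak limit of the pull-backs of $R_i$ to $\tX\times\tX$ under $(x,z)\mapsto(x,g_iz)$. On a given compact set, $R_g$ vanishes for $g$ outside some $\bK_{\lambda'}$. So for $\bB\in\mathcal R$ we can form
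\[
R_\bB=\int_\bB R_g\,d\mu(g).
\]
Since $\bB$ and $\mu$ are right invariant, $R_\bB$ descends to $\tX\times X$. This operation preserves positivity and commutes with $dd^c$. Pushing forward to $\tX$ and letting $\bB$ vary, we obtain an $\mathcal M$-valued current $\langle R\rangle$ on $\tX$. It is equivariant if the $R_i$ come from $Y_i^2/G_i$. In the same way, currents on $Y_i$ supported in the fibres of $\overline{U_{\lambda i}}$ over $\overline F$ average to currents on $X$.

\medskip
\emph{Step 2. The energy.} Fix $N\ge2$. Put $u=\max(\varphi_{3\lambda_0i},-N)$ and $T=\omega_2+dd^cu$, and let $\overline U$ be the closure of $\{u<0\}$. Define positive equivariant $\mathcal M$-valued distributions on $\tX$ by
\[
e_N=\bigl\langle-u\,(T^2+T\wedge\omega_2+\omega_2^2)\bigr\rangle,\qquad m_N=\bigl\langle\one_{\overline U}\,T^2\bigr\rangle .
\]
Evaluating on $\bS\in\mathcal R$ and multiplying by $\omega^2$ turns them into measures on $X$. Denote the total masses by $\|e_N\|$ and $\|m_N\|$.

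We have $dd^c\bigl(u(T^2+T\wedge\omega_2+\omega_2^2)\bigr)=T^3$, and this current vanishes outside $\overline U$. For a positive $(1,1)$-form $\beta$ on the first factor, the positivity of $T+\omega_1$ gives $T^3\wedge\beta+3T^2\wedge\omega_1\wedge\beta\ge0$. Hence
\begin{equation}\label{e-super}
3m_N\,\omega-dd^ce_N\ge0 .
\end{equation}
By Stokes' theorem, $\int_{\overline U}T^2\wedge\omega_1^2=\int_{\overline U}\omega_2^2\wedge\omega_1^2\le Cv_i$. So $\|m_N\|\le C$, independently of $N$. The norm of a positive element of $\mathcal M$ is its value on $\bS$, and the value of \eqref{e-super} on $\bS$ is a positive current on $X$ of mass $3\|m_N\|$. It follows that, for every test form $\beta$ on $\tX$,
\begin{equation}\label{e-bounded}
\|dd^ce_N(\beta)\|_{\mathcal M}\le C_\beta\quad\text{for all }N.
\end{equation}

On the other hand, apply Lemma \ref{l-mass} with $(3i,2a)$ in place of $(t,a)$, for the powers of two $a\le N/2$. Multiply by $a$ and sum, using
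\[
\sum_aa\,\one_{\{u\le-2a/3\}}\le3|u|.
\]
Integrate over $x\in F$, average over $\bS$ as in Step 1, and integrate over $X$. The exact terms disappear, and Lemma \ref{l-share} gives
\begin{equation}\label{e-large}
\|e_N\|\ge c\sum_aa\int_\bS d_a\,d\mu\ge c'\log N .
\end{equation}

\medskip
\emph{Step 3. The limit.} The sequence $e_N/\|e_N\|$ defines a nonzero positive equivariant distribution $h$ with values in the Banach ultrapower of $\mathcal M$. By Kakutani's theorem this ultrapower is again an $L^1$-space. By \eqref{e-bounded} and \eqref{e-large}, $dd^ch=0$. So $h$ is a pluriharmonic map, and it is constant by Proposition \ref{p-L1}. Its value is then $\Gamma$-invariant.

Testing $e_N$ against a fixed nonzero nonnegative test function and normalizing, we therefore obtain almost invariant probability measures in $\mathcal M$. Their square roots are almost invariant unit vectors in the Koopman representation on $L^2(\mathcal R)$. By property (T) there is an invariant unit vector. The square of its modulus defines $\nu$.
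\end{proof}

For a commensurability class $\kappa$, let $\bS_\kappa\in\mathcal R$ be the part of $\bS$ covered by the blocks $\bA g$ of our family with $\bA\in\kappa$. By Section \ref{ss-approx}, these countably many sets are disjoint up to null sets. Moreover $\gamma\bS_\kappa=\bS_{\gamma\kappa\gamma^{-1}}$. Choose $\kappa$ with $\nu(\bS_\kappa)>0$. Its orbit is finite, and we obtain the following.

\begin{cor}\label{c-comm}
There are a normal subgroup $\Gamma_0\subset\Gamma$ of finite index and an ultra approximate group $\bA$, of class $\kappa$, such that $\nu(\bS_\kappa)>0$ and $\gamma\bA\gamma^{-1}$ is commensurable with $\bA$ for all $\gamma\in\Gamma_0$.
\end{cor}

\subsection{Proof of the theorems}\label{ss-end}
Let $\rho\colon\mathbf\Gamma\to P$ be the homomorphism that takes limits in the compact group $P$. It maps internal sets to closed sets, and the preimage of an open subgroup is internal. Let $P_0$ be the closure of $\Gamma_0$, an open normal subgroup of $P$.

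We may replace $\bA$ by any commensurable ultra approximate group. First replace it by $\bA^2\cap\rho^{-1}(P_0)$. Then apply Theorem \ref{t-bgt} and replace $A_i$ by $A_i^4\cap\Lambda_i$. We can thus assume
\begin{equation}\label{e-HAL}
H_i\subset A_i\subset\Lambda_i\subset P_0,
\end{equation}
where $H_i\lhd\Lambda_i$ and $\Lambda_i/H_i$ is nilpotent of bounded class. Put $\Sigma=\rho(\bA)$. The next two lemmas contradict each other, which proves Proposition \ref{p-main}.

\begin{lem}
The set $\Sigma$ is infinite.
\end{lem}

\begin{proof}
Suppose it is finite. Choose an open subgroup $O\subset P$ with $O\cap\Sigma^2=\{1\}$. Then $\bA'=\bA^2\cap\rho^{-1}(O)$ is commensurable with $\bA$ and lies in $\ker\rho$. Let $\bN\subset\ker\rho$ be the group generated by the $\Gamma_0$-conjugates of $\bA'$. The set $\bS_\kappa$ is covered by countably many double cosets $\bN g\Gamma$, and $\Gamma_0$ permutes such double cosets. Choose $g$ with $\nu(\bN g\Gamma\cap\bS_\kappa)>0$. This double coset is preserved by a subgroup $\Gamma_1\subset\Gamma_0$ of finite index.

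The sets $\bN g\gamma$, for $\gamma\in\Gamma$, are disjoint, since their images under $\rho$ are distinct. So for $\gamma\in\Gamma_1$ there is a unique $\sigma(\gamma)\in\Gamma$ with $\gamma g\in\bN g\sigma(\gamma)$, and $\sigma$ is a homomorphism. The formula
\[
\bB\longmapsto\nu(\bB\Gamma\cap\bS_\kappa)
\]
defines a nonzero finite measure on $\bN g$. It is absolutely continuous with respect to $\mu$ and invariant under the action $h\mapsto\gamma h\sigma(\gamma)^{-1}$ of $\Gamma_1$. A suitable superlevel set of its density is invariant and has finite positive measure, so it agrees with an internal set up to a null set.

We thus get finite sets $B_i\subset\Gamma$ with $|B_i|\to\infty$ that are almost invariant under this action. By property (T) for $\Gamma_1$, the unit vectors $|B_i|^{-1/2}\one_{B_i}\in\ell^2(\Gamma)$ approach the space of invariant vectors. They tend weakly to zero, so infinitely many elements of $\Gamma$ have finite orbits. If $h\ne h'$ are two of them, then $h'h^{-1}$ commutes with a subgroup of finite index in $\Gamma$. This contradicts Lemma \ref{l-ji}.
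\end{proof}

\begin{lem}
The set $\Sigma$ is finite.
\end{lem}

\begin{proof}
Suppose it is infinite. Let $J\ni1$ be a finite symmetric generating set of $\Gamma_0$.

\medskip
\emph{Step 1. The nonabelian composition factors of $H_i$ have bounded order.}

By Corollary \ref{c-comm} and \eqref{e-HAL}, there is $k$ such that $[H_i:H_i\cap s\Lambda_is^{-1}]\le k$ for $s\in J$ and almost all $i$. Call a finite group \emph{small} if its nonabelian composition factors have order at most $k!$. Small groups are closed under subgroups, quotients and extensions. Let $H_i^\#$ be the least normal subgroup of $H_i$ with small quotient. It has no nontrivial small quotient, so it is perfect and has no proper subgroup of index at most $k$. Hence it lies in $s\Lambda_is^{-1}$, then in $sH_is^{-1}$, and then in $sH_i^\#s^{-1}$. So the finite group $H_i^\#$ is normalized by $\Gamma_0$. By Lemma \ref{l-ji} it is trivial.

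\medskip
\emph{Step 2. Reduction to the case where the $H_i$ become dense.}

The set $\Sigma'=\Sigma^4\cup\bigcup_{s\in J}s\Sigma^2s^{-1}$ is covered by finitely many closed sets $x_j\Sigma$. Choose an open normal subgroup $O$ of $P$, inside $P_0$, that misses those $x_j\Sigma$ which do not contain $1$. The others lie in $\Sigma^2$, so $O\cap\Sigma'\subset\Sigma^2$. It follows that $\Sigma_0=O\cap\Sigma^2$ is a closed subgroup normalized by $J$, hence by $P_0$. Finitely many of its cosets cover $\Sigma$, so it is infinite.

The finitely many $P$-conjugates of $\Sigma_0$ are normal in $P_0$, and their product is open by Lemma \ref{l-ji}. Take a minimal subfamily with open product. After conjugating it, we may assume that it contains $\Sigma_0$. Let $R$ be the product of its other members. Then $P_0/R$ is infinite, and the image of $\Sigma_0$ in it is open. So the image of $\rho(\mathbf\Lambda)$ is open. The image $Q$ of $\rho(\bH)$ is normal in the latter with nilpotent quotient, so $Q$ is open too.

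Let $P_1\subset P_0$ be the preimage of $Q$. It contains almost all $H_i$. Replace $\Lambda_i$, $A_i$ and $\Gamma_0$ by $\Lambda_i\cap P_1$, $A_i^2\cap P_1$ and $\Gamma_0\cap P_1$, and choose $J$ anew. Now $Q$ is an infinite profinite group, topologically generated by $J$, and $\rho(\bH)$ maps onto it. By Step 1 all finite quotients of $Q$ are small. Moreover:
\begin{itemize}
\item[($*$)] for each $d$ and almost all $i$, no proper open subgroup of $Q$ of index at most $d$ contains the image of $H_i$.
\end{itemize}

\medskip
\emph{Step 3. The contradiction.}

Since $H_i$ is finite, we can choose a finite quotient $Q_i$ of $Q$, of least order, onto which $H_i$ does not map. Drop the index $i$ from the images $H\subset A\subset\Lambda$ in $Q_i$, and let $M$ be a minimal normal subgroup of $Q_i$. By minimality, $Q_i=MH$.

If $\Lambda=Q_i$, then $Q_i/H$ is a nontrivial nilpotent quotient of $Q$. Its abelianization is nontrivial and of bounded order, contrary to ($*$). So $\Lambda$ is a proper subgroup, and $[Q_i:\Lambda]\to\infty$ by ($*$).

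By Corollary \ref{c-comm}, boundedly many left translates of $A$ cover $A^2J$. Since $Q_i=MH$ and $H\subset A$, there is a subset $I\subset M$ of bounded size with $A^2J\subset IA^2$. The set $\langle I\rangle A^2$ is stable under right multiplication by $J$. Hence
\[
Q_i=\langle I\rangle A^2=\langle I\rangle\Lambda,\qquad\text{and so}\qquad|\langle I\rangle|\to\infty .
\]
If $M$ is nonabelian, it is a power of a simple group of order at most $k!$. A subgroup of such a power generated by boundedly many elements has bounded order. So $M$ is abelian.

Then $\Lambda\cap M$ is normal in $Q_i=M\Lambda$ and different from $M$, hence trivial. Thus $H=A=\Lambda$ and $Q_i=M\rtimes H$. We may now take $I=M\cap HJH$. This set has bounded size, is invariant under conjugation by $H$, and generates $M$. So the centralizer $H'$ of $M$ in $H$ has bounded index. The subgroups $M\times H'$ then have bounded index in $Q_i$, and they have abelian quotients $M$ of unbounded order. This is impossible, since $Q$ has finitely many open subgroups of each index, all with finite abelianization.
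\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-big}]
If $X$ is not of general type and $\pi$ is infinite, then a subgroup of finite index in $\pi$ maps onto $\mathbb Z$. This follows from the Enriques--Kodaira classification and, for elliptic surfaces, from the fact that $\pi$ is an extension of the orbifold fundamental group of the base by a quotient of $\mathbb Z^2$ \cite[Chapter II]{FM94}. Inducing a character then gives a representation of $\pi$ with infinite image. So $X$ is of general type, and Proposition \ref{p-main} shows that $\Omega_X$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \cite[Theorem 0.1]{BKT13}, every finite dimensional complex representation of $\pi$ has finite image. Since $\Omega_X$ is not big, $\alg(X)$ is finite by Theorem \ref{thm-big}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-local}]
The link is the circle bundle of the anti-ample normal bundle of the exceptional surface. By Theorem \ref{thm-main}, this surface has a finite \'etale cover with trivial algebraic fundamental group. Pull the circle bundle back to this cover. The profinite completion of its fundamental group is topologically generated by the fibre, so it equals the completion of its first homology group. The fibre is torsion in homology because the Euler class is not torsion. Hence this group is finite.
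\end{proof}

\end{document}
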